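\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\up}{\underline{p}}
\newcommand{\rdown}[1]{\lfloor #1 \rfloor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
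\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Quasi-$F$-regular varieties are of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that globally quasi-$F$-regular varieties are of Fano type, that quasi-$F^\infty$-split varieties are limits of Calabi--Yau pairs, and that $\Q$-Gorenstein quasi-$F$-split singularities with a log resolution are log canonical.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Two theorems tie Frobenius splittings to the minimal model program. Hara and Watanabe showed that $\Q$-Gorenstein strongly $F$-regular singularities are klt, and that $\Q$-Gorenstein normal $F$-pure singularities are log canonical \cite{HW02}. Schwede and Smith removed the $\Q$-Gorenstein hypothesis and made the statement global: a globally $F$-regular variety is of Fano type, and a normal $F$-split variety is of Calabi--Yau type \cite{SS10}. Both theorems use the fact that a splitting of $\cO_X \to F^e_*\cO_X$ is a section of $(1-p^e)K_X$, and hence defines a boundary.

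Yobuko's quasi-$F$-splittings \cite{Yob19} replace $\cO_X$ by the Witt vectors $W_n\cO_X$, and they exist on many varieties which are not $F$-split. Tanaka, Witaszek, and Yobuko extended the notion to higher powers of Frobenius, and defined an analogue of global $F$-regularity \cite{TWY}. In this theory a splitting is a Witt differential form, and it does not come with a boundary. The purpose of this article is to construct one.

Throughout, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$.

\begin{definition}[{\cite[Proposition 3.19, Subsection 3.7, Definition 4.1]{TWY}}]\label{d-intro}
Let $X$ be a normal variety and let $\Delta$ be a $\Q$-divisor with $\rdown{\Delta}=0$. The pair $(X,\Delta)$ is \emph{$n$-quasi-$F^e$-split} if some $W_n\cO_X$-linear map $\alpha$ completes the diagram
\[
\begin{tikzcd}
W_n\cO_X(\Delta) \arrow[r, "F^e"] \arrow[d, "R^{n-1}"'] & F^e_*W_n\cO_X(p^e\Delta) \arrow[d, dashed, "\alpha"] \\
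\cO_X=\omega_X(-K_X) \arrow[r, "\up^{n-1}"] & W_n\omega_X(-K_X).
\end{tikzcd}
\]
It is \emph{quasi-$F^e$-split} if this holds for some $n$, and \emph{quasi-$F^\infty$-split} if it is quasi-$F^e$-split for all $e$. It is \emph{globally quasi-$F$-regular} if there is an integer $n$ with the following property: for each effective $\Q$-divisor $E$ there is $\epsilon\in\Q_{>0}$ such that $(X,\Delta+\epsilon E)$ is $n$-quasi-$F^e$-split for all $e$.
\end{definition}

\noindent The case $e=1$ is Yobuko's quasi-$F$-splitting. Our main result is the theorem of Schwede and Smith for global quasi-$F$-regularity.

\begin{theorem}[Theorem \ref{t-fano}]\label{t-intro-fano}
Let $(X,\Delta)$ be a globally quasi-$F$-regular pair, where $X$ is a normal quasi-projective variety. Then there is an effective $\Q$-divisor $\Gamma$ such that $(X,\Delta+\Gamma)$ is klt and $-(K_X+\Delta+\Gamma)$ is ample.
\end{theorem}

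\noindent We assume neither that $K_X+\Delta$ is $\Q$-Cartier nor that a resolution of singularities exists. Thus a projective globally quasi-$F$-regular variety is of Fano type, and an affine one is of klt type. The closest earlier result is \cite[Theorem A]{KTTWYY3}, by which $\Q$-Gorenstein quasi-$F$-regular singularities are klt. That theorem is local, and it says nothing about smooth projective varieties. Its proof uses quasi-test ideals, whose definition requires $K_X+\Delta$ to be $\Q$-Cartier.

The same construction applies to quasi-$F^\infty$-splittings.

\begin{theorem}[Theorem \ref{t-CY}]\label{t-intro-CY}
Let $(X,\Delta)$ be a quasi-$F^\infty$-split pair, where $X$ is a normal quasi-projective variety. Then there is an effective ample Cartier divisor $Z$ such that, for every $\epsilon\in\Q_{>0}$, some $\Q$-divisor $\Theta\geq\Delta-\epsilon Z$ satisfies
\[
K_X+\Theta\sim_{\Q}0 \qquad\text{and}\qquad (X,\Theta)\text{ is sub-klt}.
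\]
\end{theorem}

\noindent In particular, $(X,\Delta)$ is log canonical whenever $K_X+\Delta$ is $\Q$-Cartier. This consequence is due to Sato, Takagi, and Yoshikawa \cite[Theorem A]{STY}, who prove it more generally for $F$-finite rings and numerically $\Q$-Cartier divisors.

Yobuko's original condition is harder to use, because it cannot be iterated. For Gorenstein rings it implies quasi-$F^\infty$-splitting \cite[Theorem H]{KTTWYY3}, but Baudin showed that this fails already for quasi-Gorenstein threefolds \cite[Theorem B]{Bau26}. He also proved that a locally quasi-$F^e$-split variety is log canonical, provided that $mp^eK_X$ is Cartier for some $m$ prime to $p$ and that a prime-to-$p$ index cover has a log resolution \cite[Theorem D]{Bau26}. For $e=1$, this covers the Cartier indices which are not divisible by $p^2$. We remove all hypotheses on $K_X$.

\begin{theorem}[Theorem \ref{t-lc}]\label{t-intro-lc}
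Let $X$ be a normal variety which is locally quasi-$F$-split, and let $f\colon Y\to X$ be a log resolution with reduced exceptional divisor $E$. Then
\[
f_*\cO_Y(m(K_Y+E))=\cO_X(mK_X)\qquad\text{for every } m\geq 1.
\]
In particular, if $K_X$ is $\Q$-Cartier, then $X$ is log canonical.
\end{theorem}

For projective varieties, the three theorems fit together as follows.
\[
\begin{tikzcd}[column sep=small]
\fbox{\text{quasi-$F$-regular}} \ar[r, Rightarrow] \ar[d, Rightarrow] &
\fbox{\text{quasi-$F^\infty$-split}} \ar[r, Rightarrow] \ar[d, Rightarrow] &
\fbox{\text{quasi-$F$-split}} \ar[d, Rightarrow, "\substack{\Q\text{-Gorenstein,}\\ \text{log resolution}}"] \\
\fbox{\text{Fano type}} &
\fbox{\text{limit of Calabi--Yau pairs}} &
\fbox{\text{log canonical}}
\end{tikzcd}
\]

\begin{remark}
The first two theorems come from an expansion of Witt forms of top degree. Once a logarithmic volume form is fixed, such a form has $n$ digits $h_0,\dots,h_{n-1}\in K(X)$. For a quasi-$F^e$-splitting, the digits are anti-pluricanonical sections, up to a polar divisor which is independent of $n$ and $e$. Each divisorial valuation is controlled by one of the digits (Theorem \ref{t-digits}), and the boundary is an average of many members of a linear system built from them. The uniform bound on the poles is modelled on the use of the square of a test element in \cite{KTTWYY3}. The averaging follows the idea of Tanaka's semi-ample perturbations \cite{Tan17}.

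For the third theorem, we show that a quasi-$F$-splitting induces a $p^{-e}$-linear map on the graded ring of any divisorial valuation. This ring need not be Noetherian. We study it by saturation and Diophantine approximation, a method which goes back to Shokurov \cite{Sho03}. The minimal model program is not used.
\end{remark}

\subsection{Future directions}
Our results fall short of the full analogue of \cite{HW02} and \cite{SS10} in three respects.
\begin{enumerate}
\item We do not know how to remove the log resolution from Theorem \ref{t-intro-lc}. It exists in dimension at most three.
\item We do not know whether one can take $\epsilon=0$ in Theorem \ref{t-intro-CY}, with a log canonical pair $(X,\Theta)$.
\item We do not know whether $(X,\Delta+\Gamma)$ in Theorem \ref{t-intro-fano} can be chosen to be globally quasi-$F$-regular.
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}

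\begin{enumerate}
\item $X$ is a normal variety of dimension $d$ over $k$, and $K$ is its function field.
\item A \emph{divisorial valuation} of $K$ is $v=\ord_E$ for a prime divisor $E$ on a normal variety with function field $K$. Its valuation ring is $\cO_v$. We say that $v$ is \emph{over $X$} if it has a centre on $X$. In this case $v(D)$ is defined for every $\Q$-Cartier $\Q$-divisor $D$ on $X$. For a finite-dimensional $k$-subspace $0\neq V\subseteq K$, we set $v(V):=\min_{f\in V}v(f)$.
\item For $0\neq\rho\in(\Omega^d_{K/k})^{\otimes m}$ and $v=\ord_E$, we set $A_v(\rho):=\ord_E(\rho)+m$.
\item Suppose that $K_X=\dv(\omega)$ and that $K_X+\Theta$ is $\Q$-Cartier. The log discrepancy of $(X,\Theta)$ at $v$ is
\[
A_v(\omega)-v(K_X+\Theta).
\]
The pair is \emph{sub-klt} if this number is positive for all $v$ over $X$. It is \emph{klt} if moreover $\Theta\geq0$.
\item A \emph{log resolution} of $X$ is a projective birational morphism from a smooth variety whose exceptional locus is a simple normal crossing divisor.
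\item Let $q=p^e$. An additive map $\sigma$ is \emph{$q^{-1}$-linear} if $\sigma(a^qf)=a\sigma(f)$ for all $a$ and $f$.
\item An element $h$ of the fraction field of a domain $G$ is \emph{almost integral} over $G$ if there is $0\neq c\in G$ with $ch^N\in G$ for all $N\geq0$. Integral elements are almost integral.
\end{enumerate}

\subsection{Witt dualising sheaves}\label{ss-Witt}

On a smooth variety, Ekedahl's theorem identifies $W_n\omega$ with the de Rham--Witt sheaf $W_n\Omega^d$ \cite[Ch.\ I, Theorem 4.1]{Eke84}. Under this identification the dual of the restriction is $\up$, and the dual of Frobenius is the Cartier operator $C$ (see \cite{Eke84} and \cite[Section 3]{Bau26}). Set
\[
M_n:=W_n\Omega^d_K.
\]
We have pairwise commuting operators
\[
\up\colon M_n\to M_{n+1},\qquad F\colon M_{n+1}\to M_n,\qquad C\colon M_n\to M_n,
\]
with $CF=R$ and $V=\up\, C$. For Witt vectors $a$ of the appropriate length, the relations of the de Rham--Witt complex \cite{Ill79} give
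\begin{equation}\label{e-relations}
\begin{aligned}
aC(\eta)&=C(F(a)\eta), &\qquad a\,\up(\eta)&=\up(R(a)\eta),\\
F(a\eta)&=F(a)F(\eta), &\qquad V(a)\eta&=\up\, C(aF(\eta)).
\end{aligned}
\end{equation}
The last relation says that $F$ is dual to the Verschiebung. Dualising the sequence $0\to F_*W_{n-1}K\to W_nK\to K\to0$, we obtain an exact sequence
\begin{equation}\label{e-exact}
0\to M_1\xrightarrow{\up^{n-1}}M_n\xrightarrow{F}M_{n-1}\to0.
\end{equation}
We call $\eta\in M_n$ \emph{regular} at a divisorial valuation $v$ if $\eta\in W_n\Omega^d_{\cO_v}$. Duality for the restriction and for Frobenius shows that
\begin{equation}\label{e-regular}
\eta\text{ is regular}\iff\up(\eta)\text{ is regular}\iff C(a\eta)\text{ is regular for all }a\in W_n\cO_v.
\end{equation}

For a $\Q$-divisor $D$ on $X$, recall that $W_n\cO_X(D)$ consists of the vectors $(a_0,\dots,a_{n-1})$ with $a_i\in\cO_X(p^iD)$. Let $M_n(D)$ be the set of $\eta\in M_n$ such that $a\eta$ is regular at $P$ for every prime divisor $P$ on $X$ and every $a\in W_n\cO_X(-D)_P$. Since $V$ maps $W_{n-1}\cO_X(-pD)$ into $W_n\cO_X(-D)$, the formulas (\ref{e-relations}) and (\ref{e-regular}) give
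\begin{equation}\label{e-FD}
F(M_n(D))\subseteq M_{n-1}(pD).
\end{equation}

\begin{setting}\label{s-main}
Let $X$ be a normal quasi-projective variety and let $\Delta$ be a $\Q$-divisor with $\rdown{\Delta}=0$. Fix a separating transcendence basis $x_1,\dots,x_d$ of $K/k$, and set
\[
\xi_n:=\dlog[x_1]\wedge\dots\wedge\dlog[x_d]\in M_n,\qquad \xi:=\xi_1,\qquad K_X:=\dv(\xi).
\]
Then $F(\xi_{n+1})=\xi_n=C(\xi_n)$. We write $A_v:=A_v(\xi)$.

Fix an effective very ample Cartier divisor $Z$ such that $X\setminus Z$ is smooth and affine, and such that $\Supp Z$ contains the supports of $\Delta$, $K_X$, and all $\dv(x_i)$. A suitable hypersurface section of a projective closure of $X$ has these properties. Set
\[
B:=2(K_X+Z_{\mathrm{red}}).
\]
The divisor $B$ is effective, because $\xi$ has at most simple poles.
\end{setting}

\section{Digits of a quasi-$F^e$-splitting}

\subsection{The filtration given by a valuation}

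\begin{definition}
Fix a divisorial valuation $v$ of $K$. For $\beta\in\Q$, set
\begin{align*}
W_nK^{>\beta}&:=\{(a_0,\dots,a_{n-1})\in W_nK\mid v(a_i)>p^i\beta\text{ for all }i\},\\
M_n^{\geq\beta}&:=\{\eta\in M_n\mid a\eta\text{ is regular at }v\text{ for all }a\in W_nK^{>-\beta}\}.
\end{align*}
The subgroups $M_n^{\geq\beta}$ form a decreasing filtration of $M_n$.
\end{definition}

\begin{lemma}\label{l-filtration}
In Setting \ref{s-main}, the following hold for every divisorial valuation $v$.
\begin{enumerate}
\item A nonzero form $\omega\in M_1$ lies in $M_1^{\geq\beta}$ if and only if $A_v(\omega)\geq\beta$.
\item $\eta\in M_n^{\geq\beta}$ if and only if $\up(\eta)\in M_{n+1}^{\geq\beta}$.
\item $C(M_n^{\geq p\beta})\subseteq M_n^{\geq\beta}$, and $[h]M_n^{\geq\beta}\subseteq M_n^{\geq\beta+v(h)}$ for $h\in K^\times$.
\item $\xi_n\in M_n^{\geq0}$. In particular, $A_v\geq0$.
\end{enumerate}
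\end{lemma}

\begin{proof}
Let $\pi$ be a uniformiser of $\cO_v$. The module $W_1K^{>-\beta}$ is generated by $\pi^{\rdown{-\beta}+1}$. Hence $\omega\in M_1^{\geq\beta}$ means that $A_v(\omega)\geq\lceil\beta\rceil$, which proves (1). Statement (2) follows from (\ref{e-relations}) and (\ref{e-regular}), since $R$ maps $W_{n+1}K^{>-\beta}$ onto $W_nK^{>-\beta}$. Statement (3) follows from the first relation in (\ref{e-relations}) and the inclusions
\[
F(W_nK^{>-\beta})\subseteq W_nK^{>-p\beta},\qquad [h]W_nK^{>-\beta-v(h)}\subseteq W_nK^{>-\beta}.
\]

For (4), write each $x_i$ as a unit times a power of $\pi$. We get $\xi_n=\eta'+\dlog[\pi]\wedge\eta''$, where $\eta'$ and $\eta''$ are regular Witt forms. The group $W_nK^{>0}$ is generated by the elements $V^i[a\pi]$ with $a\in\cO_v$, and
\[
V^i[a\pi]\cdot\dlog[\pi]=V^i([a]\,d[\pi])
\]
is regular.
\end{proof}

\subsection{Digits and their poles}

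\begin{lemma}\label{l-expansion}
In Setting \ref{s-main}, every $\eta\in M_n$ can be written uniquely as
\begin{equation}\label{e-expansion}
\eta=\sum_{j=0}^{n-1}\up^{\,n-1-j}\,C^j([h_j]\,\xi_{j+1}),\qquad h_j\in K.
\end{equation}
We call $h_0,\dots,h_{n-1}$ the \emph{digits} of $\eta$. The digits of $F(\eta)$ are $h_1,\dots,h_{n-1}$.
\end{lemma}

\begin{proof}
The operator $F$ kills the term with $j=0$. For $j\geq1$, we have
\[
F\big(C^j([h]\,\xi_{j+1})\big)=C^j([h^p]\,\xi_j)=C^{j-1}([h]\,\xi_j).
\]
Since $M_1=K\xi$, the lemma follows from (\ref{e-exact}) by induction on $n$.
\end{proof}

By Lemma \ref{l-filtration}, for every divisorial valuation $v$,
\begin{equation}\label{e-term}
\text{the $j$-th term of (\ref{e-expansion}) lies in } M_n^{\geq v(h_j)/p^j}\text{ if }h_j\neq0.
\end{equation}
Inequalities for $\dv(h)$ are understood to hold when $h=0$.

\begin{proposition}\label{p-poles}
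In Setting \ref{s-main}, let $D$ be a $\Q$-divisor supported in $Z$. Then the digits of any $\eta\in M_n(D)$ satisfy
\[
\dv(h_j)+p^jD+B\geq0\qquad\text{for } 0\leq j\leq n-1.
\]
\end{proposition}

\begin{proof}
By (\ref{e-FD}) and induction on $n$, the inequality holds for $j\geq1$. To treat $h_0$, let $P$ be a prime divisor on $X$ and set $v:=\ord_P$. Denote by $D_P$ and $B_P$ the coefficients of $P$ in $D$ and $B$.

Suppose that $P\not\subseteq\Supp Z$. Then $\eta$, the forms $\xi_{j+1}$, and the digits $h_1,\dots,h_{n-1}$ are regular at $P$. By (\ref{e-expansion}) and (\ref{e-regular}), so is $h_0\xi$. As $\xi$ generates $\omega_X$ at $P$, we get $v(h_0)\geq0$.

Suppose that $P\subseteq\Supp Z$. Then $A_v=B_P/2$. We have $\eta\in M_n^{\geq-D_P}$, because $W_nK^{>D_P}\subseteq W_n\cO_X(-D)_P$. For $j\geq1$,
\[
v(h_j)/p^j\geq-D_P-B_P/p^j\geq-D_P-B_P/2.
\]
By (\ref{e-term}), it follows that $\up^{n-1}(h_0\xi)\in M_n^{\geq-D_P-B_P/2}$. Lemma \ref{l-filtration}(1) and (2) now give $v(h_0)+B_P/2\geq-D_P-B_P/2$.
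\end{proof}

\begin{theorem}\label{t-digits}
In Setting \ref{s-main}, assume that $(X,\Delta)$ is $n$-quasi-$F^e$-split. Then there are $h_0,\dots,h_{n-1}\in K$, not all zero, such that
\begin{enumerate}
\item $\dv(h_j)\geq p^{e+j}(K_X+\Delta)-B$ for every $j$, and
\item $\min_j v(h_j)/p^{e+j}\leq A_v$ for every divisorial valuation $v$ of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\alpha$ as in Definition \ref{d-intro}, where $1\in\cO_X$ is identified with $\xi\in\omega_X(-K_X)$. By duality for Frobenius, there is $\eta\in M_n$ such that $\alpha(a)=C^e(a\eta)$ at the generic point. The diagram gives
\[
C^e(\eta)=\up^{n-1}(\xi).
\]
Twisting $\alpha$ by $K_X$ at a prime divisor $P$, we see that $C^e(a\eta)$ is regular at $P$ for all $a\in W_n\cO_X(p^e(K_X+\Delta))_P$. Hence $\eta\in M_n(-p^e(K_X+\Delta))$ by (\ref{e-regular}).

Let $h_0,\dots,h_{n-1}$ be the digits of $\eta$. They are not all zero, since $\eta\neq0$. Proposition \ref{p-poles} gives (1). For (2), set $\beta:=\min_jv(h_j)/p^j$. Then $\eta\in M_n^{\geq\beta}$ by (\ref{e-term}). By Lemma \ref{l-filtration}, we get $C^e(\eta)\in M_n^{\geq\beta/p^e}$, and therefore $A_v\geq\beta/p^e$.
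\end{proof}

\section{Construction of boundaries}

\subsection{Averaging}

In Setting \ref{s-main}, for a divisorial valuation $v$ over $X$, we set
\[
\|v\|:=A_v+v(Z).
\]
This number is positive. Indeed, both summands are non-negative. If $v(Z)=0$, then the centre of $v$ meets the smooth variety $X\setminus Z$, on which $\xi$ is regular, and so $A_v\geq1$.

The following inequality of Izumi type is our substitute for Bertini's theorem and for resolution of singularities.

\begin{lemma}\label{l-izumi}
In Setting \ref{s-main}, let $V\subseteq K$ be a finite-dimensional $k$-subspace. Then there is a constant $c>0$ such that $|v(f)|\leq c\|v\|$ for all $0\neq f\in V$ and all divisorial valuations $v$ over $X$.
\end{lemma}

\begin{proof}
Define $\Pi\colon K\to K$ by $C(f\xi)=\Pi(f)\xi$. By Lemma \ref{l-filtration}(1) and (3),
\begin{equation}\label{e-Pi}
\Pi^e(f)\in k^\times\quad\Longrightarrow\quad v(f)\leq(p^e-1)A_v.
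\end{equation}

We first treat a single function $y\in K^\times$. Write $X\setminus Z=\Spec S$. Since $y$ is a quotient of elements of $S$, we may assume that $y\in S$. Then $\dv(y)+NZ\geq0$ for some $N$, which gives the lower bound. The regular ring $S$ is strongly $F$-regular, and $\Pi^e$ generates $\Hom_S(F^e_*S,S)$. Hence $\Pi^e(yy')=1$ for some $e$ and some $y'\in S$. The upper bound for $v(y)$ follows from (\ref{e-Pi}) and the lower bound for $v(y')$.

Now let $f_1,\dots,f_r$ be a basis of $V$. The lower bound follows from $v(f)\geq\min_iv(f_i)$. As $\bigcap_eK^{p^e}=k$, the $f_i$ are linearly independent over $K^{p^e}$ for some $e$. We may therefore choose $y_i\in K$ with $\Pi^e(y_if_j)=\delta_{ij}$. If $f=\sum\lambda_jf_j$ and $\lambda_i\neq0$, then $\Pi^e(y_if)\in k^\times$. Thus $v(f)\leq(p^e-1)A_v-v(y_i)$, and the first case applies to the finitely many $y_i$.
\end{proof}

\begin{theorem}\label{t-boundary}
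In Setting \ref{s-main}, assume that $(X,\Delta)$ is quasi-$F^e$-split. Then for every $\delta\in\Q_{>0}$ there is a $\Q$-divisor $\Theta$ such that
\[
\Theta\geq\Delta-\frac{1}{p^e}B-\delta Z,\qquad K_X+\Theta\sim_{\Q}0,\qquad\text{and}\qquad(X,\Theta)\text{ is sub-klt}.
\]
\end{theorem}

\begin{proof}
Take $n$ and $h_0,\dots,h_{n-1}$ as in Theorem \ref{t-digits}, and set $D:=K_X+\Delta-B/p^e$. Let $V_1$ be the $k$-span of the functions $h_j^{p^{n-1-j}}$. Let $V_0\subseteq H^0(X,\cO_X(Z))$ be a finite-dimensional subspace which generates $\cO_X(Z)$. For $a\in\Z_{>0}$, set $s:=ap^{e+n-1}$, and let $V$ be the span of the products in $V_1^aV_0$. Theorem \ref{t-digits} gives
\[
\dv(f)\geq sD-Z\quad\text{for } f\in V,\qquad\quad v(V)\leq sA_v-v(Z)\quad\text{for $v$ over $X$}.
\]
As $D$ is supported in $Z$, we may fix $a$ so large that $(sD-Z)/(s+1)\geq D-\delta Z$.

Set $r:=\dim V$ and take $c$ from Lemma \ref{l-izumi}. Fix $N\geq\max\{r,4cr\}$, and choose $f_1,\dots,f_N\in V$ such that any $r$ of them form a basis. For each $v$, the elements $f\in V$ with $v(f)>v(V)$ form a proper subspace. It contains fewer than $r$ of the $f_i$, and each of those satisfies $v(f_i)-v(V)\leq2c\|v\|$. Therefore
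\[
\frac1N\,v(f_1\cdots f_N)\leq v(V)+\frac12\|v\|\leq(s+1)A_v-\frac12\|v\|<(s+1)A_v.
\]
Define $\Theta$ by
\[
K_X+\Theta:=\frac{\dv(f_1\cdots f_N)}{N(s+1)}.
\]
Then $K_X+\Theta\geq D-\delta Z$, and $A_v-v(K_X+\Theta)>0$ for every $v$ over $X$.
\end{proof}

\subsection{Fano type and Calabi--Yau type}

\begin{theorem}\label{t-fano}
Let $X$ be a normal quasi-projective variety and let $\Delta$ be a $\Q$-divisor with $\rdown{\Delta}=0$. Assume that for every effective $\Q$-divisor $E$ there is $\epsilon\in\Q_{>0}$ such that $(X,\Delta+\epsilon E)$ is quasi-$F^\infty$-split. Then there is an effective $\Q$-divisor $\Gamma$ such that $(X,\Delta+\Gamma)$ is klt and $-(K_X+\Delta+\Gamma)$ is ample.
\end{theorem}

\noindent The hypothesis holds for globally quasi-$F$-regular pairs, and also for the feebly globally quasi-$F$-regular pairs of \cite[Definition 4.2]{TWY}.

\begin{proof}
Choose $Z$ and $B$ as in Setting \ref{s-main}, and take $\epsilon$ for $E:=Z$. The same $Z$ and $B$ serve for the pair $(X,\Delta+\epsilon Z)$. Set $\delta:=\epsilon/3$ and pick $e$ with $B/p^e\leq\delta Z$. Theorem \ref{t-boundary}, applied to this pair, yields a sub-klt pair $(X,\Theta)$ with $K_X+\Theta\sim_\Q0$ and $\Theta\geq\Delta+\delta Z$.

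Set $\Gamma:=\Theta-\Delta-\delta Z\geq0$. Then $-(K_X+\Delta+\Gamma)\sim_\Q\delta Z$ is ample. The pair $(X,\Delta+\Gamma)$ is klt, since $\Delta+\Gamma$ is obtained from $\Theta$ by subtracting an effective $\Q$-Cartier divisor.
\end{proof}

\begin{theorem}\label{t-CY}
In Setting \ref{s-main}, assume that $(X,\Delta)$ is quasi-$F^\infty$-split. Then the following hold.
\begin{enumerate}
\item For every $\epsilon\in\Q_{>0}$ there is a sub-klt pair $(X,\Theta)$ with $\Theta\geq\Delta-\epsilon Z$ and $K_X+\Theta\sim_\Q0$.
\item If $K_X+\Delta$ is $\Q$-Cartier, then $(X,\Delta)$ is log canonical.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Theorem \ref{t-boundary} with $\delta:=\epsilon/2$ and with $e$ so large that $B/p^e\leq\delta Z$. In the case of (2), the divisor $\Theta-\Delta+\epsilon Z$ is effective and $\Q$-Cartier. Hence the log discrepancy of $(X,\Delta)$ at $v$ is greater than $-\epsilon\,v(Z)$, and we let $\epsilon$ tend to zero.
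\end{proof}

\begin{corollary}
Let $X$ be a normal quasi-projective variety which is globally quasi-$F$-regular.
\begin{enumerate}
\item If $X$ is projective, then $-K_X$ is big.
\item If $\dim X=3$ and $p>5$, then $X$ is Cohen--Macaulay. If moreover $X$ is projective, then it is rationally chain connected.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{t-fano}, $-K_X$ is the sum of an ample and an effective $\Q$-divisor, which gives (1). For $p>5$, the underlying variety of a three-dimensional klt pair is Cohen--Macaulay \cite{ABL22}, and a projective threefold of Fano type is rationally chain connected \cite{GNT19}. Thus (2) also follows from Theorem \ref{t-fano}.
\end{proof}

\noindent For $\Q$-Gorenstein threefolds, the Cohen--Macaulay property holds in every characteristic by \cite[Theorem D]{KTTWYY3}.

\section{Quasi-$F$-splitting and log canonicity}

\subsection{Graded rings of valuations}

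\begin{setting}\label{s-graded}
Let $X=\Spec S$ be a normal affine variety and let $v=\ord_E$ be a divisorial valuation over $X$, with uniformiser $\pi$. We write $\bar f$ for the leading term of $f\in K^\times$ in
\[
\gr_vK=k(E)[t,t^{-1}],\qquad t:=\bar\pi.
\]
Set $G:=\gr_vS\subseteq k(E)[t]$ and $L:=k(E)(t)$. Then $L$ is the fraction field of $G$. Each graded piece $G_a$ is a finite module over $G_0$, which is the coordinate ring of the centre of $v$.

Let $y_1,\dots,y_{d-1}\in\cO_v$ lift a separating transcendence basis of $k(E)$. The \emph{leading term} of a pluricanonical form
\[
\rho=h\,(\dlog\pi\wedge dy_1\wedge\dots\wedge dy_{d-1})^{\otimes m}
\]
is $\bar\rho:=\bar h\,(\dlog t\wedge d\bar y_1\wedge\dots\wedge d\bar y_{d-1})^{\otimes m}\in(\Omega^d_{L/k})^{\otimes m}$. It does not depend on $\pi$ or on the $y_i$, and $v(h)=A_v(\rho)$.
\end{setting}

\begin{proposition}\label{p-leading}
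In Setting \ref{s-graded}, assume that $X$ is quasi-$F$-split. Then there are a power $q=p^e>1$, a rational number $b\geq0$, and a nonzero $q^{-1}$-linear map $\sigma\colon\gr_vK\to\gr_vK$ such that $\sigma(G)\subseteq G$ and $\sigma$ sends degree $a$ to degree $a/q-b$.
\end{proposition}

\begin{proof}
For some $n$, there is a $W_nS$-linear map $\psi\colon F_*W_nS\to S$ with $\psi(1)=1$ \cite[Subsection 3.1]{TWY}. Extend it to $F_*W_nK\to K$. For $0\leq j<n$, set $\psi_j(f):=\psi(V^j[f])$. Then $\psi_j(S)\subseteq S$ and $\psi_j(a^{p^{j+1}}f)=a\psi_j(f)$. Define
\[
b_j:=\sup_{f\in K^\times}\Big(\frac{v(f)}{p^{j+1}}-v(\psi_j(f))\Big).
\]
Since $F_*W_n\cO_v$ is a finite $W_n\cO_v$-module, we have $b_j<\infty$. If $\psi_j\neq0$, then the supremum is attained, as it is taken over a subset of $p^{-j-1}\Z\cup\{-\infty\}$. Moreover, $b_0\geq0$ because $\psi_0(1)=1$.

Set $b:=\max_jb_j$, let $j$ be the largest index with $b_j=b$, and set $q:=p^{j+1}$. We have
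\[
[f+f']-[f]-[f']=\sum_{i\geq1}V^i[P_i(f,f')],
\]
where $P_i$ is a homogeneous polynomial of degree $p^i$. If $v(f),v(f')\geq a$, then it follows that
\[
v\big(\psi_j(f+f')-\psi_j(f)-\psi_j(f')\big)\geq\min_{i\geq1}\Big(\frac aq-b_{j+i}\Big)>\frac aq-b.
\]
Hence $\psi_j$ induces an additive map from the degree $a$ part of $\gr_vK$ to the degree $a/q-b$ part. The latter is zero if $a/q-b\notin\Z$. The sum $\sigma$ of these maps has the required properties.
\end{proof}

An $F$-finite discrete valuation ring $O$ with $k\subseteq O$ and fraction field $L$ has a $p$-basis $z_1,\dots,z_d$. Here $z_1$ is a uniformiser, and $z_2,\dots,z_d$ lift a $p$-basis of the residue field. We set $\theta_O:=dz_1\wedge\dots\wedge dz_d$.

\begin{lemma}\label{l-adjunction}
In Setting \ref{s-graded}, let $\fp$ be a prime ideal of $G$ such that $O:=G_\fp$ is an $F$-finite discrete valuation ring. If $\rho\in H^0(X,\cO_X(mK_X))$ and $A_v(\rho)=0$, then $\bar\rho\in O\cdot\theta_O^{\otimes m}$.
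\end{lemma}

\begin{proof}
Let $v'$ be the divisorial valuation of $K(s)$ given by $v'(\sum f_is^i)=\min_i(v(f_i)+i)$. It has uniformiser $s$ and residue field $L$, in which $\pi/s$ maps to $t$. The extended Rees algebra
\[
\cR:=S[s,s^{-1}]\cap\cO_{v'}
\]
is a Krull domain with $\cR/s\cR=G$. Let $T$ be its localisation at the preimage of $\fp$, so that $T/sT=O$. Lift $z_1,\dots,z_d$ to elements of $T$, denoted by the same letters.

We first check that $T$ is Noetherian. Its maximal ideal is $(s,z_1)$. It contains the field $k(z_2,\dots,z_d)$, over which $K(s)$ has transcendence degree two, and so $\dim T\leq2$. For a height one prime $\mathfrak q$, every prime ideal of $T/\mathfrak q$ is therefore finitely generated, and $T/\mathfrak q$ is Noetherian by Cohen's theorem. A Krull domain with this property is Noetherian by the theorem of Mori and Nishimura \cite[Theorem 12.7]{Mat89}.

The elements $s,z_1,\dots,z_d$ form a $p$-basis of $\cO_{v'}$. Let $\partial$ be one of the dual derivations. We claim that $\partial(T)\subseteq T$. The derivation $\partial$ preserves $\cO_{v'}$, and a nonzero multiple of it preserves the finitely generated algebra $S[s,s^{-1}]$. Hence the $T$-module $N$ generated by $1$ and $\partial(T)$ is a fractional ideal, and so it is finite. From $O=O^p[z_1,\dots,z_d]$ we get
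\[
T=T^p[s,z_1,\dots,z_d]+s^pT.
\]
Thus $N=T+s^pN$, and $N=T$ by Nakayama's lemma.

Set $\theta:=dz_1\wedge\dots\wedge dz_d\wedge ds$. Let $\rho'$ be the $m$-canonical form on $K(s)$ obtained from $\rho$ by wedging each tensor factor with $ds$. The localisation of $T$ at a height one prime is either $\cO_{v'}$ or a local ring of $X\times\mathbb G_m$ of codimension one. The form $\rho'$ is regular at each of these rings; at $v'$ this follows from $A_v(\rho)=0$. By the claim, the polyvector field dual to $\theta$ is also regular at each of them. Hence $\rho'/\theta^{\otimes m}\in T$. Modulo $s$, this element is $\bar\rho/\theta_O^{\otimes m}$.
\end{proof}

\subsection{Extension of pluricanonical forms}

\begin{theorem}\label{t-lc}
Let $X$ be a normal variety which is covered by quasi-$F$-split open subsets. Let $f\colon Y\to X$ be a log resolution with reduced exceptional divisor $E=E_1+\dots+E_r$. Then
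\[
f_*\cO_Y(m(K_Y+E))=\cO_X(mK_X)\qquad\text{for every }m\geq1.
\]
If $K_X$ is $\Q$-Cartier, then $X$ is log canonical.
\end{theorem}

\begin{proof}
The first statement implies the second. Indeed, it gives $K_Y+E\geq f^*K_X$, and the simple normal crossing pair $(Y,E)$ is log canonical.

We may assume that $X=\Spec S$ is quasi-$F$-split. Write $v_j:=\ord_{E_j}$. Suppose for a contradiction that some $\rho_0\in H^0(X,\cO_X(m_0K_X))$ has $A_{v_j}(\rho_0)<0$ for some $j$.

\medskip
\noindent\textbf{Step 1.} \emph{Choice of an exceptional divisor.}

As $X$ is affine and $f$ is projective and birational, there is an effective divisor $D$ on $Y$ such that $-D$ is ample. After adding the divisor of an element of $S$, we may assume that $E\subseteq\Supp D$. Set
\[
\lambda:=\max_j\frac{-A_{v_j}(\rho_0)}{v_j(D)}>0,
\]
and number the $E_j$ so that the maximum is attained at $v:=v_1$. Choose $N$ such that $N\lambda\in\Z$ and $-N\lambda D$ is very ample, and set $m:=Nm_0$. For $h\in H^0(Y,\cO_Y(-N\lambda D))\subseteq S$, we have
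\[
\rho_h:=h\rho_0^{\otimes N}\in H^0(Y,\cO_Y(m(K_Y+E))).
\]
If $h$ generates $\cO_Y(-N\lambda D)$ at the generic point of $E_1$, then $A_v(\rho_h)=0$. Since $\dim f(E_1)<\dim E_1$, we can choose two such sections $h,h'$ for which $(h/h')|_{E_1}$ is transcendental over $k(f(E_1))$.

We now use Setting \ref{s-graded} for $v$. Take $\sigma$, $q=p^e$, and $b$ from Proposition \ref{p-leading}, and extend $\sigma$ to $L$. For $0\neq\theta\in\Omega^d_{L/k}$, there is a unique $g_\theta\in L^\times$ such that
\[
\sigma(y)\,\theta=C^e(y\,g_\theta\,\theta)\qquad\text{for all }y\in L.
\]
It satisfies $g_{a\theta}=a^{q-1}g_\theta$ for $a\in L^\times$. Therefore, for $\rho\in\{\rho_h,\rho_{h'}\}$, the element
\[
u_\rho:=\big(\bar\rho/\theta^{\otimes m}\big)^{q-1}g_\theta^m\in L^\times
\]
does not depend on $\theta$.

\medskip
\noindent\textbf{Step 2.} \emph{The element $u_\rho$ is almost integral over $G$.}

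Cover $E_1$ by finitely many open subsets $U_1,\dots,U_l$ of $Y$ with the following property. On each $U_i$ there are \'etale coordinates $\pi,y_1,\dots,y_{d-1}$ such that $E_1=\{\pi=0\}$ and $E\subseteq\{\pi y_1\cdots y_{d-1}=0\}$. Set
\[
\theta_i:=\dlog\bar\pi\wedge\dlog\bar y_1\wedge\dots\wedge\dlog\bar y_{d-1},\qquad g_i:=g_{\theta_i}.
\]
Since $C(\theta_i)=\theta_i$, we have $\sigma(1/g_i)=1$. Since $\rho$ is a section of $m(K_Y+E)$ with $A_v(\rho)=0$, the element
\[
u_\rho/g_i^m=(\bar\rho/\theta_i^{\otimes m})^{q-1}
\]
is a regular function on $U_i\cap E_1$. As $E_1$ is proper over $\Spec G_0$, every valuation ring of $L$ which contains $G$ contains one of these functions.

Assume that $u_\rho$ is not almost integral over $G$. By Proposition \ref{p-appendix}, there is a prime ideal $\fp$ such that $O:=G_\fp$ is an $F$-finite discrete valuation ring and $u_\rho\notin O$. We have $\sigma(O)\subseteq O$, and the map $y\mapsto C^e(y\theta_O)/\theta_O$ generates $\Hom_O(F^e_*O,O)$. Hence $g_{\theta_O}\in O$. Together with Lemma \ref{l-adjunction}, this gives $u_\rho\in O$, which is a contradiction.

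\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

The form $\theta_1$ has degree zero, so $g_1$ is homogeneous of degree $-qb$. Hence $u_\rho$ is homogeneous of degree $-mqb\leq0$. By Step 2, there is a nonzero $c\in G$, which we may take to be homogeneous, with $cu_\rho^i\in G$ for all $i\geq0$. Since $G$ has no elements of negative degree, $u_\rho$ has degree zero. Since $G_{\deg c}$ is a finite $G_0$-module, $u_\rho$ is algebraic over the fraction field $k(f(E_1))$ of $G_0$. Then so is
\[
u_{\rho_h}/u_{\rho_{h'}}=\big((h/h')|_{E_1}\big)^{q-1}.
\]
This contradicts the choice of $h$ and $h'$.
\end{proof}

\section{Appendix: $p^{-e}$-linear maps on non-Noetherian domains}

This appendix proves the algebraic statement used in Step 2 above. It is independent of the rest of the article.

\begin{setting}\label{s-appendix}
Let $L$ be a finitely generated field extension of $k$, and let $G\subseteq L$ be a $k$-subalgebra with fraction field $L$. Let $\sigma\colon L\to L$ be a nonzero $q^{-1}$-linear map with $\sigma(G)\subseteq G$, where $q=p^e>1$. We call $c\in G$ a \emph{test element} if, for every $0\neq c'\in G$, we have $c\in\sigma^j(c'G)$ for all $j\gg0$.
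\end{setting}

The test elements form a $\sigma$-stable ideal. Every localisation of $G$ is $\sigma$-stable, and test elements remain test elements in it.

\subsection{Test elements}

The next lemma is standard for Noetherian rings, and the usual argument applies.

\begin{lemma}\label{l-test}
In Setting \ref{s-appendix}, the following hold.
\begin{enumerate}
\item There is a nonzero test element.
\item If $c$ is a test element and $h\in L$ is almost integral over $G$, then $ch\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finitely generated subalgebra $A\subseteq G$ with fraction field $L$. Choose $0\neq a\in A$ such that $A_a$ is regular and $\sigma$ generates $\Hom_{A_a}(F^e_*A_a,A_a)$. Then $a^{N_0}\in\sigma(A)$ for some $N_0$.

Every nonzero $c'\in G$ divides, in $G$, a nonzero element of $A$. So for (1) we need only consider $c'\in A$. As $A_a$ is strongly $F$-regular, $a^N\in\sigma^j(c'A)$ for some $j$ and $N$. This implies
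\[
a^{\lceil N/q\rceil+N_0}\in\sigma^{j+1}(c'A).
\]
Iterating, we find that $a^{2N_0+1}\in\sigma^j(c'A)$ for all $j\gg0$. This proves (1).

For (2), take $0\neq c'\in G$ with $c'h^N\in G$ for all $N\geq 0$, and write $c=\sigma^j(c'y)$ with $y\in G$. Then $ch=\sigma^j(c'yh^{q^j})\in G$.
\end{proof}

\begin{lemma}\label{l-DVR}
In Setting \ref{s-appendix}, assume that $1$ is a test element and that $G$ is local, with maximal ideal $\fp=\sqrt{zG}$ for some $z\neq0$. Then $G$ is an $F$-finite discrete valuation ring.
\end{lemma}

\begin{proof}
By Lemma \ref{l-test}(2), $G$ contains every element which is almost integral over it. As $1/z\notin G$, it follows that $\bigcap_Nz^NG=0$. For $0\neq h\in G$, set
\[
\nu(h):=\sup\{a/b\mid a\geq0,\ b\geq1,\ h^b\in z^aG\}.
\]
Then $\nu(hh')\geq\nu(h)+\nu(h')$ and $\nu(h^N)=N\nu(h)$, and $\nu$ is positive on $\fp$. If $\nu(h)\geq a$ for an integer $a\geq0$, then $z(h/z^a)^N$ is integral over $G$ for all $N$. Hence $h/z^a$ is almost integral, and $h\in z^aG$.

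Write $1=\sigma^j(yz)$ with $y\in G$, and set $Q:=q^j$. If $\nu(h)>1-1/Q$, then $zh^Q\in z^QG$, and so $h=\sigma^j(yzh^Q)\in zG$. Thus $\nu$ takes no value in the interval $(1-1/Q,1)$. Applying this to powers, we see that $\nu\geq1/Q$ on $\fp$. Hence $\fp^Q\subseteq zG$.

Let $r\geq1$ be minimal with $\fp^r\subseteq zG$, and pick $y'\in\fp^{r-1}\setminus zG$. Then $(y'/z)\fp\subseteq G$. This ideal is not contained in $\fp$, for otherwise $y'/z$ would be almost integral. So $(y'/z)\fp=G$, and $\fp$ is principal. Since $\bigcap_N\fp^N=0$, the ring $G$ is a discrete valuation ring.

Finally, we argue as in \cite{DS18}. If $y_1,\dots,y_l\in G$ form a basis of $L$ over $L^q$, then $h\mapsto(\sigma(hy_i))_i$ embeds $F^e_*G$ into $G^{\oplus l}$. Hence $G$ is $F$-finite.
\end{proof}

\subsection{Saturation}

\begin{proposition}\label{p-appendix}
In Setting \ref{s-appendix}, take $u,g_1,\dots,g_l\in L^\times$ and $m\in\Z_{>0}$. Assume that
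\begin{enumerate}
\item $\sigma(1/g_i)=1$ for every $i$,
\item every valuation ring of $L$ which contains $G$ contains some $u/g_i^m$, and
\item $u$ is not almost integral over $G$.
\end{enumerate}
Then there is a prime ideal $\fp$ of $G$ such that $G_\fp$ is an $F$-finite discrete valuation ring and $u\notin G_\fp$.
\end{proposition}

\begin{proof}
Fix a nonzero test element $c$. Write $g_i=b_i/b_0$ with $b_0,\dots,b_l\in G$, where $b_0\in cG$ and $b_0/u\in G$.

\medskip
\noindent\textbf{Step 1.} \emph{A spectral norm.}

Set $H:=G[u,u^{-1}]$. For $h\in H$, define
\[
o(h):=\sup\{j\in\Z\mid h\in u^{-j}G[u^{-1}]\},\qquad\chi(h):=\lim_{N\to\infty}o(h^N)/N.
\]
By (3) we have $u\notin G[u^{-1}]$, so $2^{-o}$ is a ring seminorm with $o(1)=0$. Let $\cW$ be its Berkovich spectrum, written additively. It consists of the semivaluations $w\colon H\to\R\cup\{\infty\}$ with $w(u)=-1$ which are non-negative on $G$. By \cite[Theorems 1.2.1 and 1.3.1]{Ber90}, $\cW$ is compact and non-empty, and
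\[
\chi(h)=\min_{w\in\cW}w(h).
\]
We record three facts.
\begin{enumerate}
\item[(a)] If $h\in G[u]$ and $\chi(h)>0$, then $h$ is integral over $G$.
\item[(b)] $\chi(h)<\infty$ for $0\neq h\in G$.
\item[(c)] If $w\in\cW$ is finite on $b_0,\dots,b_l$, then $w(b_i)-w(b_0)\leq-1/m$ for some $i$.
\end{enumerate}
In (a), a power of $h$ lies in $G[u]\cap G[u^{-1}]$, and hence in every valuation ring containing $G$. If (b) failed for $h$, then (a) and Lemma \ref{l-test}(2) would give $chu^N\in G$ for all $N$, contrary to (3). For (c), assumption (2) shows that the elements $g_i^m/u$ generate the unit ideal of the $G$-algebra which they generate. The semivaluation $w$ extends to this algebra, so $w(g_i^m/u)\leq0$ for some $i$.

\medskip
\noindent\textbf{Step 2.} \emph{There are an index $i$ and $0\neq f\in b_0G$ such that, for $N\gg0$,}
\begin{equation}\label{e-gain}
f^N/g_i\in cG\qquad\text{and}\qquad\chi(f^N/g_i)>N\chi(f)+\frac1{2m}.
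\end{equation}

Consider the function
\[
\Lambda(\mathbf n):=\min_{w\in\cW}\sum_{j=0}^ln_j\,w(b_j),\qquad\mathbf n=(n_0,\dots,n_l)\in\R_{>0}^{l+1}.
\]
It is concave and homogeneous, and it is finite by (b). If $w$ attains the minimum at $\mathbf n$, then $(w(b_j))_j$ is a supergradient of $\Lambda$ at $\mathbf n$. A finite concave function is differentiable at some point, and the supergradients at nearby points converge to the gradient there \cite[Theorems 24.5 and 25.5]{Roc70}. By (c), there are therefore an index $i$ and a non-empty open cone $\mathcal C\subseteq\R_{>0}^{l+1}$ such that
\[
w(b_i)-w(b_0)<-\frac1{2m}
\]
for every $w$ attaining the minimum at a point of $\mathcal C$.

Choose an integral point $\mathbf n\in\mathcal C$ and set $f:=\prod_jb_j^{n_j}$. For $N\gg0$, the element $f^N/g_i=f^Nb_0/b_i$ is a monomial in the $b_j$ whose exponent lies in $\mathcal C$. Evaluating it at a semivaluation which attains the minimum gives (\ref{e-gain}).

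\medskip
\noindent\textbf{Step 3.} \emph{Construction of a test element.}

By Diophantine approximation, there are an arbitrarily large integer $N$ and an integer $a\geq0$ with
\[
0\leq a-N\chi(f)<\frac1{2mq}.
\]
Set $h:=f^Nu^a\in G[u]$ and $\varphi:=h^{q-1}/g_i$. By (\ref{e-gain}), we have $\varphi\in cG[u]$ and
\[
\chi(\varphi)>(q-1)(N\chi(f)-a)+\frac1{2m}>0.
\]
For $M\gg0$, the element $h\varphi^M/c^2$ thus lies in $G[u]$ and has $\chi>0$. By (a) and Lemma \ref{l-test}(2), we get $h\varphi^M\in cG$. In particular, $h\varphi^M$ is a test element.

Assumption (1) gives $\sigma(h\varphi)=\sigma(h^q/g_i)=h$. By induction on $j$,
\[
\sigma^j\big(h\varphi^{1+q+\dots+q^{j-1}}\big)=h.
\]
Taking $j\gg0$, we conclude that $h$ lies in $G$ and is a test element.

\medskip
\noindent\textbf{Step 4.} \emph{Localisation.}

Choose $w\in\cW$ with $w(f)=\chi(f)$. Then $w(h)=N\chi(f)-a\leq0$, and so $w(h)=0$ because $h\in G$. As $w(u)=-1$, it follows that $u\notin G_h$.

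On the other hand, $h/u\in G[u]$ since $b_0/u\in G$, and $\chi(h/u)\geq1$. By (a) and Lemma \ref{l-test}(2), $h^2/u\in G$. Hence $z:=1/u$ is a nonzero non-unit of $G_h$.

Let $\fp\subseteq G$ be the contraction of a prime of $G_h$ which is minimal over $z$. The test element $h$ is invertible in $G_\fp$, so $G_\fp$ is an $F$-finite discrete valuation ring by Lemma \ref{l-DVR}. Since $z$ lies in its maximal ideal, $u\notin G_\fp$.
\end{proof}

\end{document}
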